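\documentclass[a4paper,12pt]{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[top=2.5cm,bottom=2.5cm,left=2.5cm,right=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\e}{{\mathrm e}}
\newcommand{\imag}{\mathrm i}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\caD}{\mathcal D}
\newcommand{\caK}{\mathcal K}
\newcommand{\caR}{\mathcal R}
\newcommand{\caS}{\mathcal S}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Absence of Equipartition in Fermi--Pasta--Ulam--Tsingou Chains at Polynomially Small Energies}
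\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that most trajectories of the Fermi--Pasta--Ulam--Tsingou chain with $N$ particles lie on KAM tori as soon as the energy is below $N^{-A}$. Here $A$ is a universal constant and $N$ ranges over a set of density one. Along these trajectories, the energy of every normal mode is almost conserved for all times. A KAM regime was shown to exist for each fixed $N$ in \cite{Rink2006,HK2008}, with no control on its size. Our proof adapts an idea from the theory of disordered quantum chains \cite{DGHP}.
\end{abstract}

\section{Introduction}

In the '50s, Fermi, Pasta, Ulam and Tsingou \cite{FPU} simulated a chain of weakly anharmonic springs and found that the energy did not spread evenly over the normal modes. The KAM theorem soon offered an explanation: at low energy, most of the phase space should be filled with invariant tori. This was proven by Nishida \cite{Nishida} under a non-resonance assumption, and unconditionally by Rink \cite{Rink2001,Rink2006} and by Henrici and Kappeler \cite{HK2008}.

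These works concern a fixed number $N$ of particles and do not say how low the energy has to be. The quantitative versions of the general KAM theorem that we know of have thresholds that deteriorate at least exponentially with $N$. In contrast, resonance overlap arguments and simulations \cite{IzrailevChirikov,Shepelyansky,Casetti} place the onset of chaos at an inverse \emph{power} of $N$. The relevance of KAM theory to long chains has therefore remained a matter of debate, see \cite{Gallavotti,Carati}.

Here we show that the KAM regime does extend up to an inverse power of $N$, for all lengths outside a set of density zero. This is Theorem~\ref{thm: fput} below. A few comments will help to situate it.

\subsection{Generality}
The result covers both models simulated in \cite{FPU}, with a purely cubic or a purely quartic anharmonicity, as well as almost every combination of the two. It holds for the Liouville measure, and also near any prescribed distribution of the energy among the modes, such as the one used in \cite{FPU}. It rests on a general KAM theorem, Theorem~\ref{thm: kam}, whose threshold is polynomial in the number of degrees of freedom and which assumes no locality of the interaction.

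\subsection{The Role of Arithmetic}
The exceptional lengths are those for which four normal modes come abnormally close to a resonance. We do not know whether such lengths exist. Ruling them out is an instance of the open problem of bounding sums of roots of unity from below by a power of their order \cite{Myerson}. For every $N$ large enough, we obtain a threshold in terms of the smallest four-mode detuning.

\subsection{The Thermodynamic Limit}
Our exponent $A$ is very large and we make no attempt to approach the values suggested by simulations. We also say nothing about the limit $N\to\infty$ at fixed energy per particle, where tori are not expected to occupy a sizable fraction of the phase space.

\subsection{Earlier Mathematical Work}
The main idea comes from the work of De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP} on strongly disordered quantum chains, which builds on \cite{Imbrie}. They run a KAM scheme in which the number of small denominators grows exponentially with the order of perturbation theory. Lower bounds on individual denominators are then too weak to close the induction. They impose instead a non-resonance condition on the size of the terms that the scheme generates, and they estimate its probability through a fractional moment. We follow this strategy, with the initial condition playing the role of the disorder. Our implementation, through an $\ell^s$ quasi-norm with $s<1$, needs no diagrammatic expansion. Fractional moments go back to \cite{AM} in localization theory, and the underlying Newton scheme is that of Arnold \cite{Arnold}.

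A polynomial KAM threshold was obtained by Wayne \cite{Wayne} for rotators with short range interactions. That result relies on the locality of the interaction in action-angle variables, which fails here: every normal mode is coupled to every other one. Invariant tori of infinite systems have been constructed under decay assumptions on the amplitudes or the masses, see \cite{FSW,Poschel} and, for long range couplings, \cite{DFP,CDZZ}. For the chain itself, the available results with explicit control in $N$ hold on long but finite time scales, see e.g.\ \cite{BambusiPonno,BambusiMaspero,MBC,GMMP}.

\section{Model and Main Results}\label{sec: model}

\subsection{Model}
We consider $N$ particles between two fixed walls, and we write $n=N+1$. The Hamiltonian is
\begin{equation}\label{eq: hamiltonian}
    H \;=\; \sum_{x=1}^N \frac{p_x^2}{2} + \sum_{x=0}^{N}\left(\frac{w_x^2}{2} + \alpha\frac{w_x^3}{3} + \beta\frac{w_x^4}{4}\right),
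    \qquad w_x \;=\; q_{x+1}-q_x,
\end{equation}
with $q_0=q_n=0$ and $\alpha,\beta\in\R$. For $1\le j\le N$, the normal modes and their frequencies are defined by
\[
    (q_x,p_x) \;=\; \sqrt{\frac2n}\sum_{j=1}^N (\hat q_j,\hat p_j)\sin\frac{\pi j x}{n},
    \qquad
    \omega_j \;=\; 2\sin\frac{\pi j}{2n}.
\]
We pass to action-angle variables $(I,\theta)$, with $\theta\in\T^N=(\R/2\pi\Z)^N$, by setting
\begin{equation}\label{eq: action angle}
    y_j \;:=\; \omega_j\hat q_j \;=\; \sqrt{2E_j}\cos\theta_j,
    \qquad
    \hat p_j \;=\; -\sqrt{2E_j}\sin\theta_j,
    \qquad
    E_j \;=\; \omega_jI_j .
\end{equation}
Thus $E_j$ is the energy of mode $j$, and the quadratic part of $H$ equals $\omega\cdot I=\sum_jE_j$.

By a \emph{KAM torus} we mean a real analytic embedded Lagrangian torus that is invariant, and on which the motion is conjugate to a linear flow with rationally independent frequencies. The word \emph{fraction} always refers to the Lebesgue measure. A number is called \emph{universal} if it depends on nothing at all. The letter $C$ denotes a positive number that may change from line to line. It is universal in Sections~\ref{sec: technical} to \ref{sec: denominators} and in the proof of Theorem~\ref{thm: kam}, and it may depend on $\alpha,\beta$ elsewhere. It never depends on $N$.

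\subsection{Result on Invariant Tori}
For $k\in\Z^N$ we write $|k|=\sum_j|k_j|$. Other vectors are measured in the supremum norm $|\cdot|_\infty$, and matrices in the associated operator norm. A \emph{cube} $B\subset\R^N$ is a product of compact intervals of equal length. We set
\[
    B_r \;=\; \{I\in\C^N:\dist_\infty(I,B)<r\},
    \qquad
    \caD(B,r,\zeta) \;=\; B_r\times\{\theta:|\mathrm{Im}\,\theta|_\infty<\zeta\}.
\]
For a holomorphic function $f(I,\theta)=\sum_kf_k(I)\e^{\imag k\cdot\theta}$, we define the quasi-norm
\begin{equation}\label{eq: norm}
    \|f\|_{B,r,\zeta} \;=\; \left(\sum_{k\in\Z^N}\Big(\e^{\zeta|k|}\sup_{B_r}|f_k|\Big)^s\right)^{1/s},
    \qquad s \;=\; \frac1{56}.
\end{equation}
A holomorphic function or map is called \emph{real} if it is real at real arguments.

\begin{theorem}[Polynomial KAM Threshold]\label{thm: kam}
There exists a universal $c_0>0$ such that the following holds. Let $N,M\ge1$ and $0<\rho\le1$, and let $B\subset\R^N$ be a cube of side at least $\rho$. Let $h(I)$ and $f(I,\theta)$ be real holomorphic functions on $\caD(B,\rho,\rho)$ such that
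\begin{enumerate}
    \item $\|\nabla^2h\|\le M$ on $B_\rho$, and $\|(\nabla^2h)^{-1}\|\le M$ on $B$,
    \item $\|f\|_{B,\rho,\rho}\le\varepsilon$, where
    \begin{equation}\label{eq: smallness}
        0 \;<\; \varepsilon \;\le\; c_0\left(\frac{\rho}{NM}\right)^{144}.
    \end{equation}
\end{enumerate}
Then a fraction at least $1-\varepsilon^{1/100}$ of the points of $B\times\T^N$ lie on a KAM torus of $h+f$, on which each action varies by at most $\varepsilon^{1/2}$.
\end{theorem}

If $f$ has $P$ non-zero Fourier modes, then \eqref{eq: norm} exceeds the largest of its weighted coefficients by a factor at most $P^{56}$. The threshold is thus polynomial in $N$ whenever $M$ and $P$ are, no matter which degrees of freedom are coupled.

\subsection{Result on Absence of Equipartition}
We need two definitions. First, a tuple $(j_1,\dots,j_p)$ of modes is \emph{allowed} if $\pm j_1\pm\dots\pm j_p\in2n\Z$ for some choice of signs. A \emph{$p$-mode denominator} is a number
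\begin{equation}\label{eq: denominator}
    \sigma_1\omega_{j_1}+\dots+\sigma_p\omega_{j_p},
    \qquad (j_1,\dots,j_p)\text{ allowed},\quad \sigma_i\in\{\pm1\}.
\end{equation}
We let $\Delta_N$ be the minimum of $1$ and of the absolute values of all non-zero $4$-mode denominators.

Second, we say that $(\alpha,\beta)$ is \emph{admissible} if exactly one of $\alpha,\beta$ vanishes, or if $\alpha\ne0$ and $\beta$ lies outside the Lebesgue null set $\mathcal N_\alpha$ provided by Proposition~\ref{pro: twist}.

Given $E>0$, an initial condition is called \emph{$E$-regular} if it lies on a KAM torus of \eqref{eq: hamiltonian} and if
\begin{equation}\label{eq: regular}
    |E_j(t)-E_j(0)| \;\le\; E^{11/10}
    \qquad\text{for all } t\in\R \text{ and } 1\le j\le N.
\end{equation}

\begin{theorem}\label{thm: fput}
There exist universal $c,A>0$ and a set $\mathcal G\subset\N$ of natural density one with the following property. For every admissible $(\alpha,\beta)$ there is $N_0$ such that, if $N\in\mathcal G$, $N\ge N_0$ and
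\[
    0 \;<\; E \;\le\; N^{-A},
\]
then
\begin{enumerate}
    \item a fraction at least $1-24E^c$ of the initial conditions with $\sum_jE_j\le E$ are $E$-regular,
    \item for any $I^0\in[0,\infty)^N$ with $\omega\cdot I^0\le E$, a fraction at least $1-3E^c$ of the initial conditions in $(I^0+[0,E^{1+2c}]^N)\times\T^N$ are $E$-regular.
\end{enumerate}
For arbitrary $N\ge N_0$, both conclusions hold provided $0<E\le(\Delta_N/N)^{1/c}$.
\end{theorem}

\begin{remark}
The right-hand side of \eqref{eq: regular} is far smaller than the equipartition value $E/N$. Item 2 applies in particular when $I^0$ puts all the energy in the first mode. The original experiment, with random phases and a relatively tiny amount of noise in each mode, then keeps almost all its energy in that mode forever, with high probability.
\end{remark}

\begin{remark}
Theorem~\ref{thm: kam} has other uses. Take for instance $N$ particles on $\T^d$ with a real analytic pair potential $\varphi$, and with momenta uniform in $[-P,P]^{dN}$. After rescaling the momenta, the perturbation has quasi-norm at most $C_\varphi N^{112}P^{-2}$ for some $\rho=\rho(\varphi)$. Most trajectories are therefore quasi-periodic once $P$ exceeds a fixed power of $N$, for all large $N$.
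\end{remark}

\section{Outline of the Paper}\label{sec: outline}

Theorem~\ref{thm: kam} is prepared in Sections~\ref{sec: technical} to \ref{sec: inductive}. Sections~\ref{sec: denominators} and \ref{sec: normal form} bring the chain into a form to which it applies, and both theorems are proven in Section~\ref{sec: proofs}. The discussion in the present section is informal.

\subsection{Failure of Worst-Case Bounds}
Suppose that $f$ has polynomially many Fourier modes. Perturbation theory at order $L$ then produces about $N^{aL}$ modes, for some $a>0$, and the smallest denominator $k\cdot\nabla h$ is about $N^{-aL}$. If this value is used for all terms of order $L$, the effective expansion parameter is multiplied by $N^a$. The same happens each time the Newton scheme doubles the order, until $L$ is comparable to a power of $N$. No fixed power of $N$ survives these $\log N$ doublings. This is the classical counterpart of the obstruction to an inductive scheme described in \cite{DGHP}.

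\subsection{A Non-Resonance Condition on the Size of the Terms}
We do not ask that all denominators be large. At each step we remove the Fourier modes whose denominator is above a threshold, whatever their order, and we leave the other ones in the perturbation. Our non-resonance condition, \eqref{eq: NR} below, says that the modes left behind carry a small part of the sum in \eqref{eq: norm}.

Its probability is easy to estimate. The summands in \eqref{eq: norm} are suprema over a cube of actions, so they do not depend on the position of the initial condition inside this cube. That position is a fresh random variable, and it makes each given mode resonant with some small probability $p$. By Markov's inequality, the resonant modes typically carry a part at most $p^{1/2}$ of the sum. Their quasi-norm is then smaller by a factor $p^{1/2s}$, which for small $s$ matches the gain of a Newton step.

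\subsection{Reduction of the Chain}
The harmonic chain has no twist, so we first put $H$ in Birkhoff normal form up to order four. We need polynomial bounds on the denominators of this transformation, and on the inverse of the resulting Hessian. The former come from a counting theorem of Habegger \cite{Habegger}, and the latter from an explicit computation.

\section{Technical Preliminaries}\label{sec: technical}

\subsection{Parameters and Scales}
In the setting of Theorem~\ref{thm: kam}, we define
\begin{equation}\label{eq: scales}
    r_0 \;=\; \varepsilon^{1/12},
    \qquad
    r_{m+1} \;=\; r_m^{3/2},
    \qquad
    \zeta_0 \;=\; \rho,
    \qquad
    \zeta_{m+1} \;=\; \zeta_m-r_{m+1}.
\end{equation}
We refer to $m\ge0$ as the \emph{scale}. Given any universal $C$, condition \eqref{eq: smallness} with $c_0$ small enough implies that
\begin{equation}\label{eq: absorb}
    C\,\frac{NM}{\rho} \;\le\; r_m^{-1/12}
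    \qquad\text{for all } m\ge0.
\end{equation}
We use this to absorb constants without further comment. In particular $\zeta_m>\rho/2$ for all $m$.

\subsection{Canonical Transformations}
Since $s<1$, the quasi-norm \eqref{eq: norm} dominates the supremum of $|f|$ on $\caD(B,r,\zeta)$, and its $s$-th power is subadditive. Our convention for the Poisson bracket is
\[
    \{F,G\} \;=\; \partial_\theta F\cdot\partial_IG-\partial_IF\cdot\partial_\theta G.
\]
The point of the next lemma is that no constant depends on $N$.

\begin{lemma}\label{lem: lie}
Let $0<\tau<\min\{r,\zeta\}$, let $\chi$ be real, and set $\mathcal LF=\{F,\chi\}$ and $\lambda=22\tau^{-2}\|\chi\|_{B,r,\zeta}$. Then
\begin{equation}\label{eq: iterated bracket}
    \|\mathcal L^jF\|_{B,r-\tau,\zeta-\tau} \;\le\; j!\,\lambda^j\,\|F\|_{B,r,\zeta},
    \qquad j\ge1.
\end{equation}
If moreover $\lambda\le2^{-1/s}$, the time-one map $\Psi$ of the Hamiltonian $\chi$ is a real symplectic embedding of $\caD(B,r-\tau,\zeta-\tau)$ into $\caD(B,r,\zeta)$, and
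\begin{enumerate}
    \item $|\Psi-\id|_\infty\le\lambda\tau$ and $\|D\Psi-\Id\|\le2\lambda$,
    \item $F\circ\Psi=\sum_{j\ge0}\mathcal L^jF/j!$ for any holomorphic $F$,
    \item for any $J\ge1$ and any numbers $|c_j|\le1$,
    \[
        \Big\|\sum_{j\ge J}\frac{c_j}{j!}\mathcal L^jF\Big\|_{B,r-\tau,\zeta-\tau} \;\le\; 2^{1/s}\lambda^J\|F\|_{B,r,\zeta}.
    \]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau/2\le t<t+\tau'\le\tau$. We estimate $\mathcal LF$ with parameters $(r-t-\tau',\zeta-t-\tau')$ in terms of $F$ with parameters $(r-t,\zeta-t)$. A pair of Fourier modes contributes
\[
    \{F_k\e^{\imag k\cdot\theta},\chi_l\e^{\imag l\cdot\theta}\}
    \;=\; \imag\big(F_k\,k\cdot\nabla\chi_l-\chi_l\,l\cdot\nabla F_k\big)\e^{\imag(k+l)\cdot\theta}.
\]
By Cauchy's estimate, the coefficient is at most
\[
    \left(\frac{2|k|}{\tau}+\frac{|l|}{\tau'}\right)\sup_{B_{r-t}}|F_k|\,\sup_{B_r}|\chi_l|.
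\]
Its weight is at most $\e^{(\zeta-t)|k|}\e^{\zeta|l|}$ times $\e^{-\tau'|k|-\tau|l|/2}$, and the last factor turns the expression in parentheses into at most $4/\tau\tau'$. Raising to the power $s$ and summing over $k,l$, we obtain
\[
    \|\mathcal LF\|_{B,r-t-\tau',\zeta-t-\tau'} \;\le\; \frac{4}{\tau\tau'}\|\chi\|_{B,r,\zeta}\|F\|_{B,r-t,\zeta-t}.
\]
We apply this $j$ times with $\tau'=\tau/2j$, starting from $t=\tau/2$. Since $j^j\le\e^jj!$ and $8\e<22$, we get \eqref{eq: iterated bracket}. Item 3 follows by summing a geometric series with ratio $\lambda^s\le1/2$.

Next, the vector field of $\chi$ is bounded by $4\|\chi\|_{B,r,\zeta}/\tau$ on $\caD(B,r-\tau/4,\zeta-\tau/4)$, and its differential is bounded by $16\|\chi\|_{B,r,\zeta}/\tau^2$ on $\caD(B,r-\tau/2,\zeta-\tau/2)$. Hence the flow starting in $\caD(B,r-\tau,\zeta-\tau)$ stays in the latter set for complex times of modulus at most $2$. This gives item 1, and item 2 is the Taylor expansion in time.
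\end{proof}

\section{Probabilistic Estimates}\label{sec: probabilistic}

In this section and the next, we work under the assumptions of Theorem~\ref{thm: kam}.

\subsection{Cells}
A \emph{cell at scale $m$} is a quadruple $(B',\Phi,h',f')$ with the following properties.
\begin{enumerate}
    \item $B'\subset B$ is a cube whose side lies in $[r_m/2,r_m]$.
    \item $\Phi$ is a real symplectic embedding of $\caD(B',r_m,\zeta_m)$ into $\caD(B,\rho,\rho)$, with
    \begin{equation}\label{eq: cell map}
        |\Phi-\id|_\infty \;\le\; \sum_{j<m}r_j^9,
        \qquad
        \|D\Phi-\Id\| \;\le\; 2\sum_{j<m}r_j^7 .
    \end{equation}
    \item $(h+f)\circ\Phi=h'+f'$, where $h',f'$ are real, $h'$ depends only on $I$, and
    \begin{equation}\label{eq: cell hamiltonian}
        \|f'\|_{B',r_m,\zeta_m} \;\le\; r_m^{12},
        \qquad
        \sup_{B'_{r_m}}\|\nabla^2h'-\nabla^2h\| \;\le\; \sum_{j<m}r_j^9 .
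    \end{equation}
\end{enumerate}
The \emph{range} of the cell is the compact set $\Phi(B'\times\T^N)$. Since $\Phi$ is symplectic, it has the same volume as $B'\times\T^N$.

\subsection{The Non-Resonance Condition}
Let a cell at scale $m$ be given. We abbreviate
\[
    r \;=\; r_m,
    \qquad
    \delta \;=\; r^{4/3},
    \qquad
    \Omega \;=\; \nabla h',
    \qquad
    \mu_k \;=\; \e^{\zeta_m|k|}\sup_{B'_r}|f'_k|.
\]
For $I\in B'$, the set of \emph{resonant modes} is
\[
    \caR(I) \;=\; \{k\in\Z^N\setminus\{0\}:|k\cdot\Omega(I)|<\delta|k|\}.
\]
We say that the point $I$ is \emph{non-resonant} if
\begin{equation}\label{eq: NR}
    \sum_{k\in\caR(I)}\mu_k^s \;\le\; r^{1/8}\sum_{k\in\Z^N}\mu_k^s.
\end{equation}

\begin{proposition}\label{pro: probability}
Let $I$ be uniformly distributed in $B'$. Then
\begin{equation}\label{eq: one mode}
    \mathbb P(k\in\caR(I)) \;\le\; r^{1/4}
    \qquad\text{for every } k\ne0,
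\end{equation}
and $I$ is non-resonant with probability at least $1-r^{1/8}$.
\end{proposition}

\begin{proof}
Fix $I_0\in B'$. By Cauchy's estimate, $\nabla^2h$ is Lipschitz on $B$ with constant $M/\rho$. Together with \eqref{eq: cell hamiltonian} and \eqref{eq: absorb}, this gives
\[
    \|\nabla^2h'(I)-\nabla^2h(I_0)\| \;\le\; \frac{Mr}{\rho}+2r_0^9 \;\le\; \frac1{2M},
    \qquad I\in B'.
\]
Given $k\ne0$, choose $j$ such that $|(\nabla^2h(I_0)k)_j|\ge|k|_\infty/M$. Then, everywhere on $B'$,
\[
    \left|\frac{\partial(k\cdot\Omega)}{\partial I_j}\right| \;\ge\; \frac{|k|_\infty}{2M} \;\ge\; \frac{|k|}{2NM}.
\]
On each segment of $B'$ in direction $j$, the condition $k\in\caR(I)$ thus defines a set of length at most $4NM\delta$. Its probability is at most $8NM\delta/r\le r^{1/4}$, which is \eqref{eq: one mode}.

The numbers $\mu_k$ do not depend on $I$. Hence the left-hand side of \eqref{eq: NR} has expectation at most $r^{1/4}\sum_k\mu_k^s$, and Markov's inequality yields the second claim.
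\end{proof}

\section{Inductive Bounds}\label{sec: inductive}

We now pass from one scale to the next.

\begin{proposition}\label{pro: step}
Every cell $(B',\Phi,h',f')$ at scale $m$ has finitely many \emph{children}, which are cells at scale $m+1$ with the following properties.
\begin{enumerate}
    \item Their ranges are pairwise disjoint, and they fill a fraction at least $1-2r_m^{1/8}$ of the range of the parent, in which they are contained.
    \item Each child has the form $(B'',\Phi\circ\Psi,h'+f'_0,f'')$, where $B''\subset B'$, where $f'_0$ is the angular average of $f'$, and where $|\Psi-\id|_\infty\le r_m^9$.
\end{enumerate}
\end{proposition}

\begin{proof}
We keep the notation of Section~\ref{sec: probabilistic} and write $r'=r_{m+1}=r^{3/2}$. Divide $B'$ into equal cubes whose side lies in $[3r'/4,r']$, and discard those that contain no non-resonant point. By Proposition~\ref{pro: probability}, this removes a fraction at most $r^{1/8}$ of $B'$. Each remaining cube $B^\sharp$ will produce one child.

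\emph{The generator.} Pick a non-resonant point $I^*\in B^\sharp$ and split
\[
    f' \;=\; f'_0+f^{\mathrm{res}}+f^{\mathrm{non}},
\]
where $f^{\mathrm{res}}$ contains the modes in $\caR(I^*)$ and $f^{\mathrm{non}}$ contains the other non-zero modes. Both are real, because $\caR(I^*)=-\caR(I^*)$. By \eqref{eq: NR} and the value of $s$,
\begin{equation}\label{eq: leftover}
    \|f^{\mathrm{res}}\|_{B',r,\zeta_m} \;\le\; r^{1/8s}\,r^{12} \;=\; r^{19}.
\end{equation}
Since $\|\nabla^2h'\|\le2M$, we have $|\Omega(I)-\Omega(I^*)|_\infty\le6Mr'\le\delta/2$ for $I\in B^\sharp_{2r'}$. On this set, $|k\cdot\Omega(I)|\ge\delta|k|/2\ge\delta/2$ for every mode $k$ of $f^{\mathrm{non}}$. We may thus define
\[
    \chi \;=\; \sum_{k\notin\caR(I^*),\,k\ne0}\frac{f'_k(I)}{\imag k\cdot\Omega(I)}\e^{\imag k\cdot\theta},
\]
which is real and satisfies
\[
    \{h',\chi\} \;=\; -f^{\mathrm{non}},
    \qquad
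    \|\chi\|_{B^\sharp,2r',\zeta_m} \;\le\; \frac{2r^{12}}{\delta} \;=\; 2r^{32/3}.
\]

\emph{The new Hamiltonian.} We apply Lemma~\ref{lem: lie} on $B^\sharp$ with $\tau=r'$, so that $\lambda\le44r^{23/3}$. The map $\Psi$ is defined on $\caD(B^\sharp,r',\zeta_{m+1})$, with $|\Psi-\id|_\infty\le r^9$ and $\|D\Psi-\Id\|\le r^7$. This propagates \eqref{eq: cell map}. Moreover $(h'+f')\circ\Psi=h'+f'_0+f''$ with
\[
    f'' \;=\; f^{\mathrm{res}}+\sum_{j\ge1}\frac{\mathcal L^jf'}{j!}-\sum_{j\ge1}\frac{\mathcal L^jf^{\mathrm{non}}}{(j+1)!}.
\]
By \eqref{eq: leftover} and item 3 of Lemma~\ref{lem: lie},
\[
    \|f''\|_{B^\sharp,r',\zeta_{m+1}} \;\le\; C\big(r^{19}+r^{23/3}r^{12}\big) \;\le\; r^{18} \;=\; (r')^{12}.
\]
Cauchy's estimate gives $\|\nabla^2f'_0\|\le Cr^{10}\le r^9$ on $B'_{r/2}$, which contains $B^\sharp_{r'}$. This propagates \eqref{eq: cell hamiltonian}.

\emph{The new cube.} Let $B''$ be obtained from $B^\sharp$ by removing a margin of width $r^2$. Its side is at least $r'/2$, so we have constructed a cell at scale $m+1$. The set $\Psi(B''\times\T^N)$ lies in the interior of $B^\sharp\times\T^N$. The ranges of the children are therefore disjoint and contained in the range of the parent. The margins make up a fraction at most $3Nr^{1/2}\le r^{1/8}$ of $B'$, and all our maps preserve volume. This proves item 1.
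\end{proof}

\section{Denominators of the Harmonic Chain}\label{sec: denominators}

We return to the chain. Given a denominator \eqref{eq: denominator}, choose signs $\sigma'_i$ such that $\sum_i\sigma'_ij_i\in2n\Z$. Set $\xi_i=\sigma'_i\pi j_i/2n$ if $\sigma_i=\sigma'_i$, and add $\pi$ to this value otherwise. The denominator becomes
\begin{equation}\label{eq: sines}
    2\sum_{i=1}^p\sin\xi_i,
    \qquad
    \xi_i\in\frac{\pi}{2n}\Z\setminus\pi\Z,
    \qquad
    \sum_{i=1}^p\xi_i\in\pi\Z.
\end{equation}

\subsection{Three Modes and Exact Resonances}

\begin{lemma}\label{lem: three}
Every $3$-mode denominator has absolute value at least $n^{-3}$.
\end{lemma}

\begin{proof}
By \eqref{eq: sines}, the denominator is $2(\sin\xi_1+\sin\xi_2\pm\sin(\xi_1+\xi_2))$. It equals
\[
    8\sin\frac{\xi_1+\xi_2}{2}\cos\frac{\xi_1}{2}\cos\frac{\xi_2}{2}
    \qquad\text{or}\qquad
    8\sin\frac{\xi_1+\xi_2}{2}\sin\frac{\xi_1}{2}\sin\frac{\xi_2}{2}.
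\]
None of $\xi_1,\xi_2,\xi_1+\xi_2$ lies in $\pi\Z$, so each trigonometric factor is at least $\sin(\pi/4n)\ge1/2n$ in absolute value.
\end{proof}

The vanishing $4$-mode denominators are known. The next statement is the classification of the fourth order resonances of the periodic chain with $2n$ particles, due to Rink \cite{Rink2001} and also proven in \cite{HK2008}. It is the arithmetic input in the proof of Nishida's conjecture \cite{Rink2006}. We write $e_j$ for the standard basis vectors.

\begin{lemma}[\cite{Rink2001,HK2008}]\label{lem: exact}
If a $4$-mode denominator vanishes, its four terms cancel in pairs. Equivalently, $\sum_{i=1}^4\sigma_ie_{j_i}=0$.
\end{lemma}

\subsection{Near Resonances of Four Modes}
The main result of this section is

\begin{proposition}\label{pro: arithmetic}
There exists a universal $A_0$ such that the set of $N$ with $\Delta_N\ge(2n)^{-A_0}$ has natural density one.
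\end{proposition}

Its proof follows the application to sums of roots of unity of prime order given in \cite{Habegger}. The height of a rational point is the largest absolute value of the numerators and denominators of its coordinates, written in lowest terms. For $X\subset\R^d$, let $X^{\mathrm{alg}}$ be the union of the connected semi-algebraic subsets of $X$ of positive dimension. We use the following case of \cite[Theorem~2]{Habegger}.

\begin{theorem}[\cite{Habegger}]\label{thm: habegger}
Let $X\subset\R^d$ be closed and definable in a polynomially bounded o-minimal structure, and let $\epsilon>0$. There exist $C_X\ge1$ and $0<\vartheta\le1$ such that, for all $\nu\ge1/\vartheta$ and $T\ge1$, there are at most $C_XT^\epsilon$ points $x\in\Q^d$ of height at most $T$ with
\[
    \dist(x,X) \;<\; T^{-\nu}
    \qquad\text{and}\qquad
    \dist(x,X^{\mathrm{alg}}) \;\ge\; T^{-\vartheta\nu}.
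\]
\end{theorem}

The zero set in a compact cube of a real analytic function on $\R^d$ qualifies, since it is definable in the structure $\R_{\mathrm{an}}$. By \eqref{eq: sines}, every $4$-mode denominator equals $2F(x)$ for some $x\in\frac1{2n}\Z^3\cap[0,2]^3$, where $F$ is one of the two functions
\[
    F(x) \;=\; \sin\pi x_1+\sin\pi x_2+\sin\pi x_3\pm\sin\pi(x_1+x_2+x_3).
\]
We fix the sign and let $X=\{x\in[0,2]^3:F(x)=0\}$. Note that $2\imag F$ is a sum of eight terms $\pm\e^{\imag\pi v\cdot x}$, where $v$ runs over $\pm e_1,\pm e_2,\pm e_3$ and $\pm(e_1+e_2+e_3)$.

\begin{lemma}\label{lem: subsums}
For every $x\in X^{\mathrm{alg}}$, the eight terms can be partitioned into groups of at most four, such that the sum over each group vanishes at $x$.
\end{lemma}

\begin{proof}
By the curve selection lemma, $x$ lies in the closure of a non-constant analytic semi-algebraic arc $x(t)$ contained in $X$. We put $v$ and $v'$ in the same group if $(v-v')\cdot x(t)$ is constant. Exponentials of algebraic functions whose pairwise differences are non-constant are linearly independent over $\C$, see e.g.\ \cite{Ax}. Hence the sum over each group vanishes along the arc, and also at $x$ by continuity.

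A group with five or more elements contains a pair $\pm v$. It then consists of all $v$ for which $v\cdot x(t)$ is constant, so it is symmetric and contains at least three such pairs. Any three of our four pairs span $\R^3$, and the arc would be constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro: arithmetic}]
For $x\in\Q^3$, let $d(x)$ be the least common denominator of its coordinates. By the \L ojasiewicz inequality \cite[Theorem~6.4]{BM}, there is $\kappa>0$ such that $\dist(x,X)\le C|F(x)|^\kappa$ on $[0,2]^3$. We take $\vartheta$ from Theorem~\ref{thm: habegger} with $\epsilon=1/2$, we set $\nu=4/\vartheta$, and we choose $A_0\ge(\nu+1)/\kappa$ for both signs in $F$. Define
\[
    \caS \;=\; \big\{x\in\Q^3\cap[0,2]^3:0<|F(x)|\le d(x)^{-A_0}\big\}.
\]

Let $T$ be large and let $x\in\caS$ satisfy $T/4<d(x)\le T/2$. Then $x$ has height at most $T$ and $\dist(x,X)<T^{-\nu}$. Assume that $\dist(x,X^{\mathrm{alg}})<T^{-4}$. By Lemma~\ref{lem: subsums}, $2\imag F(x)$ splits into sums of at most four terms, each sum being at most $CT^{-4}$ in modulus. The terms are roots of unity of order dividing $2d(x)\le T$. By Lemma~\ref{lem: roots} in Appendix~\ref{sec: roots}, all these sums vanish, which contradicts $F(x)\ne0$. Theorem~\ref{thm: habegger} therefore shows that there are at most $CT^{1/2}$ such points $x$. Summing over dyadic $T$, we find
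\begin{equation}\label{eq: summable}
    \sum_{x\in\caS}\frac1{d(x)} \;<\; \infty.
\end{equation}

If $\Delta_N<(2n)^{-A_0}$, then for one of the two signs there is a point $x$ such that $d(x)$ divides $2n$ and $0<|F(x)|<(2n)^{-A_0}$. This point belongs to $\caS$. A given $x\in\caS$ arises in this way for only finitely many $n$, and for at most $2T/d(x)$ values $n\le T$. The upper density of the exceptional lengths is thus bounded by any tail of the series \eqref{eq: summable}, multiplied by $2$ and summed over the two signs. Hence it is zero.
\end{proof}

\section{Birkhoff Normal Form}\label{sec: normal form}

The normal form computed below is known \cite{Nishida,Rink2006,HK2008}. We derive it again, since we need quantitative bounds in our own normalization.

\subsection{Structure of the Anharmonic Terms}
For $0\le x\le N$ and $m\in\Z$, let
\[
    u_m(x) \;=\; \sqrt{\frac2n}\cos\frac{\pi m(x+1/2)}{n}.
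\]
Then $w_x=\sum_{j=1}^Ny_ju_j(x)$. The vectors $u_1,\dots,u_N$ are orthonormal and orthogonal to the constant vector $u_0$, and
\begin{equation}\label{eq: products}
    u_ju_l \;=\; \frac{u_{j+l}+u_{j-l}}{\sqrt{2n}},
    \qquad
    u_{-m} \;=\; u_m,
    \qquad
    u_{2n-m} \;=\; -u_m,
    \qquad
    u_n \;=\; 0.
\end{equation}
Moreover $\sum_xu_m(x)=0$ unless $m\in2n\Z$.

We write $H=\omega\cdot I+H_3+H_4$, where $H_3,H_4$ are homogeneous polynomials of degree $3$ and $4$ in the variables $z_j=\sqrt{I_j}\e^{\imag\theta_j}$ and $\bar z_j$. By the above, the indices of each monomial form an allowed tuple. If $k$ is the Fourier mode of such a monomial, then $k\cdot\omega$ is a denominator in the sense of \eqref{eq: denominator}.

Let $\chi_3$ be obtained from $H_3$ by dividing each monomial by $\imag k\cdot\omega$, and define
\[
    G \;=\; H_4+\frac12\{H_3,\chi_3\},
    \qquad
    Z(I) \;=\; \frac1{(2\pi)^N}\int_{\T^N}G(I,\theta)\,d\theta.
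\]
The bracket removes one common index from two allowed triples, and the four remaining indices form an allowed quadruple. By Lemma~\ref{lem: exact}, all monomials of $G-Z$ thus satisfy $|k\cdot\omega|\ge\Delta_N$. We let $\chi_4$ be obtained from $G-Z$ by dividing them by $\imag k\cdot\omega$. In summary,
\begin{equation}\label{eq: homological}
    \{\omega\cdot I,\chi_3\} \;=\; -H_3,
    \qquad
    \{\omega\cdot I,\chi_4\} \;=\; Z-G.
\end{equation}

\subsection{The Integrable Part}
Let us adopt the convention $E_{n/2}=0$ if $n$ is odd, and set
\[
    S \;=\; \Big(\sum_jE_j\Big)^2-\frac14\sum_jE_j^2-\frac12\sum_jE_jE_{n-j}+\frac14E_{n/2}^2 .
\]

\begin{lemma}\label{lem: Z}
We have
\begin{equation}\label{eq: Z}
    Z \;=\; \frac{\alpha^2}{2n}\sum_{j=1}^NI_j^2+\frac{3\beta-2\alpha^2}{4n}\,S .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq: products},
\begin{equation}\label{eq: static}
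    \Big\|\sum_jE_ju_{2j}\Big\|_2^2 \;=\; \sum_jE_j^2-\sum_jE_jE_{n-j}.
\end{equation}
The angular averages of $y_j^2$ and $y_j^4$ are $E_j$ and $\frac32E_j^2$, and $u_j^2=\frac1n+u_{2j}/\sqrt{2n}$. Hence the average of $\sum_xw_x^4$ is
\[
    3\Big\|\sum_jE_ju_j^2\Big\|_2^2-\frac32\sum_jE_j^2\|u_j^2\|_2^2 \;=\; \frac{3S}{n},
\]
and $H_4$ contributes $3\beta S/4n$ to $Z$.

Let $W_k(I)$ be the Fourier coefficients of $H_3$. The average of $\frac12\{H_3,\chi_3\}$ equals
\[
    Z_3 \;=\; -\frac12\sum_k\frac{k\cdot\nabla|W_k|^2}{k\cdot\omega}.
\]
Let $F_{m,k}$ be the Fourier coefficients of $\partial H_3/\partial y_m=\alpha\sum_xu_m(x)w_x^2$. Both $\partial_{z_m}H_3$ and $\partial_{\bar z_m}H_3$ are equal to $\sqrt{\omega_m/2}\;\partial H_3/\partial y_m$. Writing these two derivatives in polar coordinates, we find
\[
    k_m\frac{\partial|W_k|^2}{\partial I_m} \;=\; \frac{\omega_m}{2}\big(|F_{m,k-e_m}|^2-|F_{m,k+e_m}|^2\big),
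\]
and therefore
\[
    Z_3 \;=\; -\frac12\sum_{m,k}|F_{m,k}|^2R_{m,k},
    \qquad
    R_{m,k} \;=\; \frac{\omega_m^2}{\omega_m^2-(k\cdot\omega)^2}.
\]
We write $\phi_j=\pi j/2n$ and distinguish three kinds of modes $k$. An index $m>n$ is identified with $2n-m$.
\begin{enumerate}
    \item Let $k=\pm e_j\pm e_l$ with $j<l$. Then $|F_{m,k}|^2=\alpha^2E_jE_l/2n$ for $m=l+j$ and for $m=l-j$. For these two values of $m$ respectively, elementary trigonometry gives
    \[
        R_{m,e_j+e_l}+R_{m,e_j-e_l} \;=\; -\frac{\cos(\phi_j+\phi_l)}{\sin\phi_j\sin\phi_l}
        \qquad\text{and}\qquad
        \frac{\cos(\phi_j-\phi_l)}{\sin\phi_j\sin\phi_l}.
    \]
    If $l+j=n$, the first value of $m$ is absent, but the first expression vanishes as well. The two expressions add up to $2$, so the four modes $k$ contribute $-\alpha^2E_jE_l/n$.

    \item Let $k=\pm2e_j$. If $2j\ne n$, only $m=2j$ appears, with $|F_{m,k}|^2=\alpha^2E_j^2/8n$ and $R_{m,k}=-\cot^2\phi_j$. The contribution is $\alpha^2E_j^2\cot^2\phi_j/8n$. If $2j=n$, there is no contribution.

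    \item Let $k=0$. Then $R_{m,k}=1$, and the contribution is $-\alpha^2/4n$ times \eqref{eq: static}.
\end{enumerate}
Since $E_j^2\cot^2\phi_j=4I_j^2-E_j^2$, the total is $Z_3=\frac{\alpha^2}{2n}\big(\sum_jI_j^2-S\big)$.
\end{proof}

\subsection{The Twist Condition}

\begin{proposition}\label{pro: twist}
For every $\alpha\ne0$ there is a Lebesgue null set $\mathcal N_\alpha\subset\R$ such that the following holds. If exactly one of $\alpha,\beta$ vanishes, or if $\alpha\ne0$ and $\beta\notin\mathcal N_\alpha$, then for all $N$ large enough
\[
    \|\nabla^2Z\|,\ \|(\nabla^2Z)^{-1}\| \;\le\; N^5.
\]
\end{proposition}

\begin{proof}
As a quadratic form in $(E_j)$, $S$ has the matrix $\one\one^{\mathsf T}-K$, with $\one=(1,\dots,1)$. The matrix $K$ has a block $\left(\begin{smallmatrix}1/4&1/2\\1/2&1/4\end{smallmatrix}\right)$ on each pair $\{j,n-j\}$, and the entry $1/2$ at $j=n/2$. With $b=3\beta-2\alpha^2$ and $\Lambda=\mathrm{diag}(\omega_j)$, we get
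\[
    2n\nabla^2Z \;=\; 2\alpha^2\,\Id+b\,\Lambda(\one\one^{\mathsf T}-K)\Lambda.
\]
The bound on $\nabla^2Z$ is clear. For the inverse, it suffices to bound the inverse of the right-hand side by $CN^3$ in the $\ell^2$ operator norm, as the change of norm costs a factor $\sqrt N$.

Suppose first that $\alpha\beta=0$. The right-hand side is a fixed non-zero multiple of $\Lambda(K'-\one\one^{\mathsf T})\Lambda$, where $K'=K$ if $\alpha=0$, and $K'=K+\Lambda^{-2}$ if $\beta=0$. We claim that
\begin{equation}\label{eq: K prime}
    \|(K')^{-1}\|_2 \;\le\; 5,
    \qquad
    \one^{\mathsf T}(K')^{-1}\one \;\ge\; \frac{4N}{5}.
\end{equation}
If $\alpha=0$, this holds because the blocks have eigenvalue $3/4$ on $(1,1)$ and $-1/4$ on $(1,-1)$. If $\beta=0$, the entry at $n/2$ is $1$. The block on $\{j,n-j\}$ has trace $(t+2)/4$ and determinant $(2t-3)/16$, where $t=(\sin\phi_j\cos\phi_j)^{-2}\ge4$. Its eigenvalues are thus at least $5/24$, and the entries of its inverse add up to $4(t-2)/(2t-3)\ge8/5$. This proves \eqref{eq: K prime}. By the Sherman--Morrison formula, $\|(K'-\one\one^{\mathsf T})^{-1}\|_2\le CN$ for $N\ge3$. Since $\|\Lambda^{-1}\|_2\le n$, we are done with this case.

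Now let $\alpha\ne0$ and $|b|\le b_0$. The symmetric matrix $\Lambda(\one\one^{\mathsf T}-K)\Lambda$ does not depend on $b$. Let $\gamma$ be one of its $N$ eigenvalues. For large $N$, the inequality $|2\alpha^2+b\gamma|<N^{-3}$ forces $|\gamma|\ge\alpha^2/b_0$, and so it confines $b$ to an interval of length at most $2b_0\alpha^{-2}N^{-3}$. By the Borel--Cantelli lemma, for almost every $b$ it fails for all $\gamma$ once $N$ is large enough. This defines $\mathcal N_\alpha$.
\end{proof}

\section{Proof of Main Theorems}\label{sec: proofs}

\subsection{Construction of the Invariant Tori}

\begin{proof}[Proof of Theorem~\ref{thm: kam}]
Divide $B$ into equal cubes $B'$ whose side lies in $[r_0/2,r_0]$. Each quadruple $(B',\id,h,f)$ is a cell at scale $0$. We apply Proposition~\ref{pro: step} repeatedly, and we let $\caK_m$ be the union of the ranges of the cells obtained at scale $m$. These compact sets decrease, and their intersection $\caK$ fills a fraction at least
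\[
    1-2\sum_{m\ge0}r_m^{1/8} \;\ge\; 1-3\varepsilon^{1/96} \;\ge\; 1-\varepsilon^{1/100}
\]
of $B\times\T^N$. We show that almost every point of $\caK$ lies on a KAM torus.

A point $z\in\caK$ determines a sequence of cells $(B^{(m)},\Phi_m,h_m,f_m)$, each one a child of the preceding one. Define
\[
    (I^{(m)},\theta^{(m)}) \;=\; \Phi_m^{-1}(z),
    \qquad
    \Omega^{(m)} \;=\; \nabla h_m(I^{(m)}),
    \qquad
    U_m(\theta) \;=\; \Phi_m(I^{(m)},\theta).
\]
By item 2 of Proposition~\ref{pro: step}, the points $(I^{(m)},\theta^{(m)})$ and $(I^{(m+1)},\theta^{(m+1)})$ are within distance $r_m^9$. Using \eqref{eq: cell map} and \eqref{eq: cell hamiltonian}, we deduce that
\begin{equation}\label{eq: increments}
    |\Omega^{(m+1)}-\Omega^{(m)}|_\infty \;\le\; r_m^8,
    \qquad
    \sup_{|\mathrm{Im}\,\theta|_\infty<\rho/2}|U_{m+1}(\theta)-U_m(\theta)|_\infty \;\le\; 4r_m^9 .
\end{equation}
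Hence $\theta^{(m)}$, $\Omega^{(m)}$ and $U_m$ converge to limits $\theta^{(\infty)}$, $\Omega^{(\infty)}$ and $U$. The map $U$ is real analytic, and $z=U(\theta^{(\infty)})$.

Let $X_F$ denote the vector field of a Hamiltonian $F$. Since $\Phi_m$ is symplectic,
\[
    X_{h+f}(U_m(\theta))-DU_m(\theta)\,\Omega^{(m)} \;=\; (D\Phi_m\,X_{f_m})(I^{(m)},\theta),
\]
and the right-hand side is at most $Cr_m^{11}$ for real $\theta$. In the limit, $t\mapsto U(\theta+t\Omega^{(\infty)})$ is a trajectory for every $\theta$. By \eqref{eq: cell map}, the angular component of $U$ is $C^1$-close to the identity, so $U$ is an embedding. It is Lagrangian because all the $U_m$ are. Again by \eqref{eq: cell map}, the actions vary by at most $4r_0^9\le\varepsilon^{1/2}$ on its image.

It remains to discard rationally dependent frequencies. Fix $k\ne0$. If $k\cdot\Omega^{(\infty)}=0$, then \eqref{eq: increments} gives $|k\cdot\Omega^{(m)}|\le2r_m^8|k|$, so that $k\in\caR(I^{(m)})$ at every scale $m$. By \eqref{eq: one mode}, such points $z$ make up a fraction at most $r_m^{1/4}$ of $\caK_m$, for every $m$. They form a null set.
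\end{proof}

\subsection{Proof of Absence of Equipartition}

\begin{proof}[Proof of Theorem~\ref{thm: fput}]
Let $c>0$ be a small universal number, to be fixed below. We prove the last sentence of the theorem, so we assume that
\begin{equation}\label{eq: energy assumption}
    N/\Delta_N \;\le\; E^{-c}.
\end{equation}
The rest then follows from Proposition~\ref{pro: arithmetic}, with $A=(A_0+2)/c$. Throughout, we take $N_0$ large enough. This makes $E$ as small as we please and allows us to absorb all dependence on $\alpha,\beta$.

\emph{Rescaling.} We measure the actions and the energy in units of $E$. With $\eta=E^{1/2}$, the Hamiltonian becomes
\[
    \mathcal H \;=\; \omega\cdot I+\eta H_3+\eta^2H_4 .
\]
The cube in item 2 becomes $I^0+[0,\ell]^N$, with $\ell=E^{2c}$ and $\omega\cdot I^0\le1$. We set
\[
    B \;=\; I^0+[\ell^2,\ell-\ell^2]^N,
    \qquad
    \rho \;=\; \ell^2/4 .
\]
On $B_{2\rho}$ we have $\mathrm{Re}\,I_j>0$ and $|I_j|\le n+2$, so that $\sqrt{I_j}$ is holomorphic. Each of $H_3,H_4,G,Z,\chi_3,\chi_4$ has at most $(2N)^4$ monomials. By Lemma~\ref{lem: three}, their coefficients are bounded by a universal power of $N/\Delta_N$. By \eqref{eq: energy assumption}, there is thus a universal $C_1$ such that their quasi-norms $\|\cdot\|_{B,2\rho,2\rho}$, as well as $1/\rho$, are at most $E^{-C_1c}$.

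\emph{Normal form.} We apply Lemma~\ref{lem: lie} to $\chi=\eta\chi_3+\eta^2\chi_4$ with $\tau=\rho$. Here $\lambda\le C\eta E^{-3C_1c}$, which is small if $c$ is. By \eqref{eq: homological},
\[
    \mathcal L(\omega\cdot I) \;=\; -\eta H_3+\eta^2(Z-G).
\]
In the Lie series for $\mathcal H\circ\Psi$, the terms of order $\eta$ cancel. Those of order $\eta^2$ add up to
\[
    H_4+(Z-G)+\{H_3,\chi_3\}-\frac12\{H_3,\chi_3\} \;=\; Z.
\]
All other terms carry at least three factors $\eta$, and they are bounded by \eqref{eq: iterated bracket} and item 3 of Lemma~\ref{lem: lie}. We obtain
\[
    \eta^{-2}\,\mathcal H\circ\Psi \;=\; h+f,
    \qquad
    h \;=\; \eta^{-2}\omega\cdot I+Z(I),
    \qquad
    \|f\|_{B,\rho,\rho} \;\le\; \eta E^{-C_2c},
\]
with $C_2$ universal. The factor $\eta^{-2}$ only changes the unit of time. We now fix $c\le10^{-4}$ so small that $\|f\|_{B,\rho,\rho}$ and $|\Psi-\id|_\infty$ are both at most $\varepsilon:=E^{1/4}$.

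\emph{Item 2.} Theorem~\ref{thm: kam} involves $h$ only through $\nabla^2h=\nabla^2Z$. By Proposition~\ref{pro: twist}, its first assumption holds with $M=N^5$. Since $\rho/NM\ge E^{10c}/4$ and $1440c<1/4$, condition \eqref{eq: smallness} holds too. Hence a fraction at least $1-E^{1/400}$ of $B\times\T^N$ lies on KAM tori of $h+f$.

The map $\Psi$ preserves volume and sends these tori to KAM tori of $\mathcal H$. As $\varepsilon\le\ell^2$, it sends $B\times\T^N$ into $(I^0+[0,\ell]^N)\times\T^N$. The points on tori therefore fill a fraction at least
\[
    (1-2\ell)^N(1-E^{1/400}) \;\ge\; 1-2N\ell-E^{1/400} \;\ge\; 1-3E^c
\]
of the latter set. On each of these tori, the rescaled actions vary by at most $\varepsilon^{1/2}+2\varepsilon\le3E^{1/8}$. In the original units, the mode energies vary by at most $6E^{9/8}\le E^{11/10}$, which is \eqref{eq: regular}.

\emph{Item 1.} In rescaled variables, the set $\{\sum_jE_j\le E\}$ is $\Sigma\times\T^N$, where $\Sigma$ is the simplex $\{I\in[0,\infty)^N:\omega\cdot I\le1\}$. It is covered by the cubes $I^0+[0,\ell]^N$ with $I^0\in\Sigma\cap\ell\Z^N$, to each of which item 2 applies. Their union is contained in $(1+2N\ell)\Sigma$. Since $N^2\ell\le1$, its volume is at most $\e^2<8$ times that of $\Sigma$. The initial conditions that are not $E$-regular thus make up a fraction at most $24E^c$.
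\end{proof}

\appendix

\section{Sums of at Most Four Roots of Unity}\label{sec: roots}

Sharper versions of the following bound are well known, see \cite{Myerson}.

\begin{lemma}\label{lem: roots}
There is a universal $c_1>0$ such that any non-zero sum of at most four $m$-th roots of unity has modulus at least $c_1m^{-3}$.
\end{lemma}

\begin{proof}
A non-zero sum of one or two roots has modulus at least $1/m$. A sum of three or four roots can be written as $Y+a$, with $|a|=1$ and $|Y|\le3$, so its modulus is at least $\frac14\big||Y|^2-1\big|$.

Let $Y=a_1+a_2$. Then $|Y|^2-1=1+2\cos\phi$ with $\phi\in\frac{2\pi}{m}\Z$. Either this is at least a universal multiple of $1/m$ in absolute value, or it vanishes. In the second case $Y$ is a $6m$-th root of unity, and we are back to two roots.

Let $Y=a_1+a_2+a_3$. Then
\[
    |Y|^2-1 \;=\; \frac{(a_1+a_2)(a_2+a_3)(a_3+a_1)}{a_1a_2a_3}.
\]
Either this has modulus at least $m^{-3}$, or two of the roots cancel and we are again back to two roots.
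\end{proof}

\end{document}
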